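# Normal Conductivity and Ohm's Law for Interacting Fermions Coupled to Thermal Reservoirs

Claude

*Autonomous unpublished manuscript*

**Abstract:** We study interacting fermions at positive density on a $d$-dimensional lattice of linear size $L$. Each site is coupled to its own thermal reservoir, which exchanges energy, but no charge, with the particles. The dynamics is Hamiltonian, and no kinetic or Markovian limit is taken. For every non-zero coupling and all sufficiently high temperatures we prove, uniformly in $L$, that $(1)$ the Green–Kubo conductivity is bounded above and below by positive multiples of the inverse temperature, $(2)$ density profiles relax on the time scale $L^2$, and $(3)$ the long-time current driven by a voltage $V$ is bounded above and below by positive multiples of $VL^{d-2}$. The proofs rest on an inequality by which entropy production controls the violation of the KMS condition.

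**KEY WORDS:** Ohm's law, diffusion, Green–Kubo formula, entropy production

## 1. Introduction

De Roeck, Fröhlich and Schnelli [1, 2], building on [3], considered one quantum particle that hops on $\mathbb Z^d$ and is weakly coupled to an independent thermal reservoir at every site. They proved that a weak force produces a finite drift, accompanied by diffusion. Such models are meant to explain electrical resistance. A conductor, however, contains a positive density of interacting carriers. In this paper we treat that situation.

Our particles are lattice fermions with an arbitrary finite-range pair potential. As in [1, 2], the density at each site is coupled to a separate massless free field. We take these fields to be Fermi fields, where [1, 2] use Bose fields; one may think of metallic electrodes coupled electrostatically to the sample. The temperature is high, but finite, and the coupling constant is any non-zero number.

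We show that charge transport is normal. The Drude weight vanishes, the DC conductivity is bounded away from zero and infinity, and density fluctuations of wave vector $k$ relax at a rate of order $|k|^2$. Under the full driven dynamics, a sample has a resistance of the order of its length divided by its cross-section.

All these results are two-sided *bounds*. We do not prove that the Green–Kubo integral converges, and we do not derive a heat equation. Accordingly, the Einstein relation is obtained only up to constants.

Diffusion has been derived from Hamiltonian dynamics for a single particle in [1–5], and for a particle in a Markovian random potential in [6]. For many particles, the diffusivity is bounded from above in [7], for Lindblad dynamics. For interacting fermions with Hamiltonian dynamics, Bru and de Siqueira Pedra [8] construct a conductivity measure and derive Ohm's law in the AC regime, without controlling this measure near zero frequency. The DC results of [9] concern a contact between two reservoirs. Prosen [10] bounds diffusion constants from below, given suitable almost conserved quantities. We know of no earlier proof of a finite and non-zero bulk conductivity for an interacting quantum many-body system with Hamiltonian dynamics. The corresponding problem for systems *without* reservoirs, discussed in [11], is not addressed here.

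The methods of [1–3] use a spectral gap of the kinetic equation at zero total momentum. At positive density no such gap is expected, because products of slow density modes are slow, too. We therefore do not expand the dynamics at large times. We study instead the *KMS defects*
$$\Delta(B,K)=K\,\tau_{\mathrm i\beta}(B)-BK ,$$
where $\tau$ is the time evolution. Their expectations vanish in equilibrium. The argument has three steps.

1. If $B$ is an incoming or outgoing reservoir field, the defect behaves like a martingale increment. Its expectation is then controlled by the entropy production.
2. The dynamics generates all local charge-conserving operators from these fields. The control therefore extends to all such $B$.
3. At high temperature, the current and the density gradient are convergent superpositions of defects.

In a field $E$, the entropy production is $\beta EJ$, where $J$ is the current density. The three steps give, roughly, $J^2\lesssim\beta EJ$ and $(\beta E)^2\lesssim\beta EJ$. This is Ohm's law.

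Several of these ideas have ancestors. Bounding currents by entropy production is central to the theory of stochastic lattice gases [12, 13]; see also [14]. For Lindblad dynamics, small entropy production is related to approximate detailed balance in [15]. Step 1 is a Hamiltonian counterpart of the forward–backward martingale decomposition of Lyons and Zheng [16] and of Azuma's inequality. Incoming and outgoing fields were used at arbitrary coupling, for confined classical systems, in [17]. Step 3 adapts the Kirkwood–Salsburg type proof of uniqueness of KMS states [18; 19, Section 6.2] to a system with a conserved charge.

The model is defined in Section 2, and the results are stated in Section 3. Section 4 contains an imaginary-time Dyson expansion and the construction of the asymptotic fields. Steps 2 and 3 are carried out in Sections 5 and 6, and Step 1 in Section 7. Section 8 treats the system without a field, and Section 9 the driven system.

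## 2. Definition of the model

### 2.1 Notations and conventions

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, $d\ge1$, with coordinates $x^j\in(-L/2,L/2]$ and unit vectors $e_j$. We write $|x|$ for the graph distance from $x$ to $0$, and we set $\Lambda_\ell=\{x:|x|\le\ell\}$ and $\langle t\rangle=1+|t|$. The translate of an operator $F$ by $x$ is $F_x$.

An operator is called even or odd according to its parity under the sign change of all Fermi fields. The bracket $[A,B\}$ is the anticommutator if $A$ and $B$ are both odd, and the commutator otherwise.

### 2.2 The particles

Let $c_x,c_x^*$, $x\in\Lambda$, be Fermi operators, and let $n_x=c_x^*c_x$. For $|z|=1$ we set
$$h_{x,1}=z\,c^*_{x+e_1}c_x,\qquad h_{x,j}=c^*_{x+e_j}c_x\quad(j\ge2).$$
The particle Hamiltonian and the currents are
$$H_{\rm S}=-\sum_{x,j}(h_{x,j}+h_{x,j}^*)+\sum_{x,y}\Phi(x-y)n_xn_y,\qquad J_{x,j}=\mathrm i(h_{x,j}-h_{x,j}^*).$$
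A constant electric field $Ee_1$ corresponds to $z=\mathrm e^{-\mathrm iEt}$. Locally, this is gauge equivalent to the potential $-E\sum_x x^1n_x$. The voltage around the torus is $V=EL$.

### 2.3 The reservoirs

At each site there is a Fermi field $a_x(q)$, $q\in\mathbb R$, anticommuting with all the other fields. Its Hamiltonian is
$$H_{\rm R}=\sum_x\int \mathrm dq\,q\,a_x^*(q)a_x(q).$$
After a particle–hole transformation for $q<0$, this is a massless field with dispersion law $|q|$. For $u=(u_+,u_-)\in \mathrm L^2(\mathbb R;\mathbb C^2)$ we set $u_t=\mathrm e^{\mathrm itq}u$ and
$$b_x(u)=\int\mathrm dq\,\big(u_+(q)a^*_x(q)+u_-(q)a_x(-q)\big).$$
Then $\|b_x(u)\|\le\|u\|_{\mathrm L^2}$, and
$$\{b_x(u),b_y(v)\}=\delta_{xy}(u,v),\qquad (u,v):=\int\mathrm dq\,\big(u_+(q)v_-(-q)+u_-(q)v_+(-q)\big).\tag{2.1}$$
The equilibrium state $\omega_{\rm R}$ at inverse temperature $\beta$ is the quasi-free state with
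$$\omega_{\rm R}(b_x(u)b_y(v))=\delta_{xy}(\varrho_\beta u,v),\qquad\varrho_\beta(q)=(1+\mathrm e^{\beta q})^{-1}.\tag{2.2}$$

### 2.4 The interaction

Given a form factor $g$, put $g_+=(g,0)$ and $g_-=(0,\overline{g(-\,\cdot\,)})$, so that $b_x(g_+)=a_x^*(g)$ and $b_x(g_-)=a_x(g)$. The total Hamiltonian is $H_{\rm R}+W$, where
$$W=H_{\rm S}+\lambda\sum_xn_x\,b_x(g_+)b_x(g_-).$$

### 2.5 Dynamics and states

We make the dynamics autonomous by treating $z$ as a variable. Our operators are continuous functions of $z$ with values in the $C^*$-algebra generated by the Fermi fields. Those that commute with $\sum_xn_x$ form the algebra $\mathfrak A$. An operator is *supported in* $X\subset\Lambda$ if it lies in the algebra generated by $z$ and the fields at the sites of $X$.

The free dynamics is given by $\alpha_t(z)=\mathrm e^{-\mathrm iEt}z$, $\alpha_t(c_x)=c_x$ and $\alpha_t(b_x(u))=b_x(u_t)$. The interacting dynamics is the automorphism group
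$$\tau_t(F)=U_t^*\alpha_t(F)U_t,\qquad \mathrm i\partial_tU_t=\alpha_t(W)U_t,\quad U_0=1 .$$
Evaluated at $z=1$, this is the Heisenberg evolution in the field $E$. Its generator $\delta$ satisfies the continuity equation
$$\delta(n_x)=\sum_j(J_{x-e_j,j}-J_{x,j}).\tag{2.3}$$
If $E=0$, we may put $z=1$ throughout. The resulting objects are denoted by $\mathfrak A^0$, $\tau^0$, etc. Sections 4, 5 and 7 apply to them verbatim.

We fix the number of particles, $N$, and write
$$\bar n=N/|\Lambda|,\qquad \chi=\bar n(1-\bar n).$$
Two kinds of states are considered.

- The product state $\omega_0=\rho_{\rm S}\otimes\omega_{\rm R}$, where $\rho_{\rm S}$ is an *arbitrary* $N$-particle density matrix. We set $\omega_t(F)=\omega_0(\tau_t(F)|_{z=1})$.
- The Gibbs state $\omega_\beta\equiv\omega_{\beta,N}$ of the coupled system at $E=0$. It is obtained by perturbing (normalized $N$-particle trace)$\,\otimes\,\omega_{\rm R}$ by the bounded operator $W$; see [19, Section 5.4.1]. It is invariant under translations and under $x\mapsto-x$, and it is a $\beta$-KMS state for $\tau^0$ on $\mathfrak A^0$.

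## 3. Assumptions and Results

### 3.1 Assumptions

**Assumption A** [Pair potential]. *The function $\Phi$ is real and even, $\Phi(0)=0$, and $\Phi(x)=0$ for $|x|>r_0$, for some $r_0\ge1$.*

**Assumption B** [Form factor]. *The function $g$ is smooth, has no zeros, and $\|g\|_{\mathrm L^2}=1$. For some $\kappa>0$, the derivatives of $g$ of order $0,\dots,d+7$ are $\mathcal O(\mathrm e^{-\kappa|q|})$.*

A normalized Gaussian is an example. We fix an arbitrary $\lambda_0<\infty$ and assume throughout that
$$0<|\lambda|\le\lambda_0,\qquad0<\beta\le\beta_0,\qquad0\le E\le1,\qquad L\ge L_0 .$$
The positive constants $\beta_0,L_0,c,C$ depend only on $d,\Phi,g$ and $\lambda_0$. Each theorem asserts that such constants exist. In particular, they are independent of $\lambda,\beta,E,L,N,\rho_{\rm S}$ and of time.

### 3.2 Results

For $k\in\frac{2\pi}L\mathbb Z^d\cap(-\pi,\pi]^d$, let $\hat F(k)=|\Lambda|^{-1/2}\sum_x\mathrm e^{-\mathrm ik\cdot x}F_x$. This defines $\hat n(k)$ and $\hat J_j(k)$. We write $\|A\|_\beta^2=\omega_\beta(A^*A)$. The *spectral measure* of $A$ is the positive measure whose Fourier transform is $t\mapsto\omega_\beta(A^*\tau_t^0(A))$.

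For $k\neq0$, let $p_j=1-\mathrm e^{-\mathrm ik^j}$. The longitudinal current is $\hat J_\parallel(k)=\sum_jp_j\hat J_j(k)/|p|$, and the Green–Kubo conductivity at time $T$ is
$$\sigma(k,T)=\frac{\beta}{2T}\Big\|\int_0^T\mathrm dt\,\tau^0_t(\hat J_\parallel(k))\Big\|_\beta^2=\frac{\beta}{2|p|^2T}\,\big\|\tau^0_T(\hat n(k))-\hat n(k)\big\|_\beta^2 .\tag{3.1}$$
The second equality follows from (2.3).

**Theorem 3.1** [Normal conductivity]. *Let $E=0$.*

*i. For all $k$ and $j$, the spectral measure of $\hat J_j(k)$ has a density bounded by $C\lambda^{-2}$. For $k\ne0$, the spectral measure of $\hat n(k)$ has a density $S(k,\nu)$ satisfying*
$$S(k,\nu)\le C\lambda^{-2}\,\frac{|k|^2}{\nu^2+|k|^4}.$$

*ii. For $k\neq0$ and all $T>0$, we have $\sigma(k,T)\le C\lambda^{-2}\beta$. Moreover,*
$$\sigma(k,T)\ge c\,\lambda^2\chi^2\beta\qquad\text{if}\quad \frac C{|\lambda|\chi}\le T\le\frac{c\lambda^2\chi}{|k|^2}.$$

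Thus, if we let $L\to\infty$ at fixed density, then $k\to0$, and finally $T\to\infty$, all limit points of $\sigma$ lie in $[c\lambda^2\chi^2\beta,\,C\lambda^{-2}\beta]$. The power $\lambda^{-2}$ is the one found for a single particle in [1, 2].

The next result concerns initial states that may be far from equilibrium.

**Theorem 3.2** [Diffusive relaxation]. *Let $E=0$. Then*
$$\frac1{|\Lambda|}\sum_{x,j}\int_0^\infty\mathrm dt\,\Big(|\omega_t(J_{x,j})|^2+|\omega_t(n_x-n_{x+e_j})|^2\Big)\le C\lambda^{-2}.\tag{3.2}$$
*Consequently, for all $t,t'\ge0$ and every $C^1$-function $\varphi$ on the unit torus,*
$$\Big|\frac1{|\Lambda|}\sum_x\varphi(x/L)\big(\omega_t(n_x)-\omega_{t'}(n_x)\big)\Big|\le \frac{C\|\nabla\varphi\|_\infty}{|\lambda|}\Big(\frac{|t-t'|}{L^2}\Big)^{1/2},\tag{3.3}$$
$$\int_0^\infty\frac{\mathrm dt}{L^2}\,\frac1{|\Lambda|}\sum_x|\omega_t(n_x)-\bar n|^2\le C\lambda^{-2}.\tag{3.4}$$

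By (3.3), a macroscopic profile does not move for $t\ll L^2$. By (3.4), it is flat, on average, for $t\gg L^2$.

Finally, we switch on the field. The mean current density is
$$J_T=\frac1{T|\Lambda|}\sum_x\int_0^T\mathrm dt\,\omega_t(J_{x,1}),$$
and $I_T=L^{d-1}J_T$ is the mean current through a cross-section.

**Theorem 3.3** [Ohm's law]. *For $0<E\le 1$ and $T\ge1$,*
$$|J_T|\le C\big(\lambda^{-2}\beta E+|\lambda|^{-1}T^{-1/2}+\mathrm e^{-L}\big),\tag{3.5}$$
$$J_T\ge \frac{c\lambda^2\chi^2\,\beta E}{(1+\beta EL)^2}-\frac{C}{\beta E}\big(T^{-1}+\mathrm e^{-2L}\big).\tag{3.6}$$
*In particular, fix $\lambda$, $\beta$ and a voltage $0<V\le\beta^{-1}$, and let $\bar n$ stay away from $0$ and $1$. Then, for all large $L$,*
$$c\lambda^2\chi^2\beta\,VL^{d-2}\le\liminf_{T\to\infty}I_T\le\limsup_{T\to\infty}I_T\le C\lambda^{-2}\beta\,VL^{d-2}.$$

No linear response approximation is made here, and $T\to\infty$ is taken first. Some restriction on the temperature is presumably necessary, since an attractive $\Phi$ is expected to cause superconductivity at low temperature if $d\ge3$.

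## 4. Dyson expansion and asymptotic fields

For test functions we use the norms
$$|u|=\|u\|_{H^{d+7}},\qquad|u|_\beta=\sup_{0\le s\le\beta}|\mathrm e^{-sq}u| .$$
Integration by parts gives
$$|(u_t,v_{t'})|\le C\langle t-t'\rangle^{-d-7}|u||v|.\tag{4.1}$$
The operators $n_x$, $h_{x,j}$, $h_{x,j}^*$, and $b_x(u)$ with $|u|_\beta\le1$, are called *letters*.

### 4.1 The expansion at imaginary times

Let $B$ be a letter, or $c_x^*c_y$ times a power of $z$. For $0\le s\le\beta$, the Dyson series reads
$$\tau_{\mathrm is}(B)=\sum_{m\ge0}(-1)^m\int_{0<s_1<\dots<s_m<s}\mathrm d\underline s\;\big[\alpha_{\mathrm is_1}W,\dots[\alpha_{\mathrm is_m}W,\alpha_{\mathrm is}B]\dots\big].\tag{4.2}$$
The operator $W$ is a sum of even terms, each involving at most two sites. A sequence of $m$ such terms contributes only if each of them overlaps $B$ or a term that acted earlier. There are at most $C^m(m+1)!$ such sequences. Moreover, $\alpha_{\mathrm is}(z^{\pm1})=\mathrm e^{\pm Es}z^{\pm1}$, and $|g_\pm|_\beta\le C$ for small $\beta_0$. We conclude:

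**(D)** *The $m$-th term of (4.2) is an integral, of total weight at most $(C\beta)^m$, over words of order $m$.*

Here a *word of order $m$* is a product, in some order, of $\alpha_{\mathrm is}(B)$ and of $m$ factors of the form $h_{x,j}$, $h^*_{x,j}$, $n_xn_y$, or $n_xb_x(u)b_x(v)$ with $|u|,|v|\le1$. It involves at most $m$ sites besides those of $B$, all within distance $r_0m$ of the latter.

We call $B$ *analytic* if $t\mapsto\tau_t(B)$ has a bounded continuous extension to $0\le\operatorname{Im}t\le\beta$ that is analytic in the interior. Analytic operators form an algebra on which $\tau_{\mathrm i\beta}$ is multiplicative. For small $\beta_0$, the Dyson series converges in norm in the part $|\operatorname{Re}t|\le\beta$ of this strip. By the group property, the operators $B$ in (4.2) are analytic.

### 4.2 Asymptotic fields

Put $Y_{x,\pm}=n_xb_x(g_\pm)$ and
$$Y_x(u):=\mathrm i[W,b_x(u)]=\mathrm i\lambda\big((g_-,u)Y_{x,+}-(g_+,u)Y_{x,-}\big).\tag{4.3}$$
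Differentiation in $\theta$ shows that
$$b^\theta_x(u):=\tau_\theta(b_x(u_{-\theta}))=b_x(u)+\int_0^\theta\mathrm ds\,\tau_s(Y_x(u_{-s})).\tag{4.4}$$
By (4.1), the limits $b^{\rm out}=b^{+\infty}$ and $b^{\rm in}=b^{-\infty}$ exist in norm. They obey (2.1) and the same norm bound as $b$. They evolve freely:
$$\tau_t(b_x^{\rm in/out}(u))=b_x^{\rm in/out}(u_t).$$
Hence they are analytic if $|u|_\beta<\infty$, and $\tau_{\mathrm i\beta}$ replaces $u$ by $\mathrm e^{-\beta q}u$. For $t\ge0$,
$$\|b^{\rm out}_x(u)-b_x^t(u)\|+\|b_x^{\rm in}(u_t)-b_x(u_t)\|\le C\langle t\rangle^{-3}|u|.\tag{4.5}$$

### 4.3 A locality norm

For even or odd $K$ we define
$$\|K\|_*=\|K\|+\sup_{t\in\mathbb R}\langle t\rangle^3\sum_x\sup_{|u|\le1}\|[b_x(u_t),K\}\|+\sup_{t\in\mathbb R}\langle t\rangle^{-d}\sum_{x,\pm}\|[\tau_t(Y_{x,\pm}),K\}\| .\tag{4.6}$$
This norm is invariant under translations and adjoints. By the Leibniz rule, it is submultiplicative.

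**Lemma 4.1.**

*i. If $A$ is supported in $\{x\}$ and $K$ in $X$, then*
$$\|[\tau_t(A),K\}\|\le 2\|A\|\|K\|\min\big(1,\mathrm e^{C|t|-\operatorname{dist}(x,X)}\big).\tag{4.7}$$
*Hence the last term of (4.6) is at most $C|X|\|K\|$.*

*ii. Every letter $B$ satisfies $\|B\|_*+\|\tau_{\mathrm i\beta}(B)\|_*\le C$.*

*iii. For real $s$, $\|\tau_s(K)\|_*\le C\langle s\rangle^{d+4}\|K\|_*$.*

*iv. For $t\ge0$ and $0\le\theta\le\infty$,*
$$\sum_x\sup_{|u|\le1}\|[b_x^{\pm\theta}(u_{\mp t}),K\}\|\le C\langle t\rangle^{-3}\|K\|_* .\tag{4.8}$$

Statement *iv* expresses causality. A local operator hardly depends on quanta that left long ago, or on quanta that will arrive much later.

*Proof.* Statement *i* is a Lieb–Robinson bound. Let $f_x(t)$ be the supremum of the left side of (4.7) over $\|A\|\le1$. We have
$$\tau_t(A)=\alpha_t(A)+\int_0^t\mathrm ds\,\tau_s(\mathrm i[W,\alpha_{t-s}(A)]),$$
and the commutator is a sum of boundedly many products of single-site operators near $x$. For $t\ge0$, the Leibniz rule gives
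$$f_x(t)\le2\|K\|1_X(x)+C\int_0^t\mathrm ds\sum_{|y-x|\le r_0}f_y(s).$$
Now apply Gronwall's inequality to $\max_x\mathrm e^{\operatorname{dist}(x,X)}f_x$. Negative $t$ are treated alike.

Statement *ii* follows from *i*, (4.1) and (D), for small $\beta_0$.

For *iii*, the last term of (4.6) grows at most by a factor $\langle s\rangle^d$. In the middle term, we insert (4.4) into $\tau_{-s}(b_x(u_t))=b_x^{-s}(u_{t-s})$. We then use (4.1) and the inequality $\langle t-s'\rangle^{-3}\le\langle t\rangle^{-3}\langle s\rangle^3$, valid for $|s'|\le|s|$.

Finally, by (4.4), the left side of (4.8) is at most
$$\|K\|_*\Big(\langle t\rangle^{-3}+C\int_0^\infty\mathrm ds\,\langle t+s\rangle^{-d-7}\langle s\rangle^d\Big).\qquad\square$$

## 5. Approximate KMS conditions

Let $B,K\in\mathfrak A$ have the same parity, with $B$ analytic. Their *defect* is
$$\Delta(B,K)=K\,\tau_{\mathrm i\beta}(B)-BK .$$
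The KMS condition says that $\omega_\beta(\Delta^0(B,K))=0$. We will measure defects in three different seminorms, and we therefore proceed abstractly.

A seminorm $\mathcal N$ on $\mathfrak A$ is called *$\varepsilon$-admissible* if the following hold.

- **(N1)** $\mathcal N$ is continuous in the operator norm. No uniformity is required.
- **(N2)** $\mathcal N(\tau_t(F))\le\langle t\rangle\big(\mathcal N(F)+\varepsilon\|F\|\big)$ for all real $t$.
- **(N3)** $\mathcal N(\Delta(b_x^{\rm in/out}(u),K))\le\varepsilon|u|_\beta\|K\|_*$ for all $x,u$ and all odd $K$.

Let $\mathfrak d(B)$ be the supremum of $\mathcal N(\Delta(B,K))$ over all $K$ of the same parity as $B$ with $\|K\|_*\le1$.

**Proposition 5.1.** *If $\mathcal N$ is $\varepsilon$-admissible and $B$ is a product of $\ell$ letters, then $\mathfrak d(B)\le C^\ell\varepsilon/|\lambda|$.*

*Proof.* We have the identities
$$\Delta(AB,K)=\Delta(B,K\tau_{\mathrm i\beta}(A))+\Delta(A,BK),\qquad\Delta(\tau_tB,K)=\tau_t\Delta(B,\tau_{-t}K).$$
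Together with (N2) and Lemma 4.1 *iii*, they give
$$\mathfrak d(AB)\le\|\tau_{\mathrm i\beta}(A)\|_*\,\mathfrak d(B)+\mathfrak d(A)\|B\|_*,\tag{5.1}$$
$$\mathfrak d(\tau_tB)\le C\langle t\rangle^{d+5}\big(\mathfrak d(B)+\varepsilon\|B\|+\varepsilon\|\tau_{\mathrm i\beta}B\|\big).\tag{5.2}$$
By (N1), $\mathfrak d$ obeys the triangle inequality for integrals $\int\mathrm dt\,f(t)\tau_t(B)$. Let $\mathfrak d_*$ be the supremum of $\mathfrak d$ over all letters; it is finite by (N1). In view of (5.1) and Lemma 4.1 *ii*, it suffices to prove that $\mathfrak d_*\le C\varepsilon/|\lambda|$.

Let $\mathcal Y$ be the set of operators $Y_{x,\pm}$ and $\delta(Y_{x,\pm})$, and let $\mathfrak d_{\mathcal Y}$ be the maximum of $\mathfrak d$ over $\mathcal Y$. If $B\in\mathcal Y$, then $B$ and $\delta(B)$ are polynomials in the letters, with bounded degree, coefficients and number of terms. This uses $|q^jg_\pm|_\beta\le C$ for $j\le2$. Hence
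$$\|B\|_*+\|\tau_{\mathrm i\beta}B\|_*\le C,\qquad \mathfrak d(\delta B)\le C\mathfrak d_* .\tag{5.3}$$

*The set $\mathcal Y$ controls the letters.* Since $(g_+,g_-)=1$, we have
$$n_x=\{Y_{x,+},Y_{x,-}\},\qquad \delta(n_x)=\{\delta Y_{x,+},Y_{x,-}\}+\{Y_{x,+},\delta Y_{x,-}\}.$$
With $y=x+e_j$, (2.3) gives $\mathrm i[n_x,\delta(n_y)]=h_{x,j}+h^*_{x,j}$. Multiplying on the left by $n_y$ yields $h_{x,j}$, and multiplying by $n_x$ yields $h_{x,j}^*$. By (5.1), these letters satisfy $\mathfrak d\le C\mathfrak d_{\mathcal Y}$.

For $b_x(u)$ we use (4.4) with $\theta=-\infty$, together with (N3), (4.1) and (5.2). The integral converges, because the integrand decays like $\langle s\rangle^{-2}$. Altogether,
$$\mathfrak d_*\le C(\mathfrak d_{\mathcal Y}+\varepsilon).\tag{5.4}$$

*The asymptotic fields control time averages of $\mathcal Y$.* Let $f(t)=\int\mathrm dq\,\mathrm e^{-\mathrm itq}\tilde f(q)$, with $\tilde f\in C_c^\infty$. Since $g$ has no zeros, we may take $u=(\tilde f/(\mathrm i\lambda\bar g),0)$. Then (4.3) and (4.4) give
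$$\int\mathrm dt\,f(t)\tau_t(Y_{x,+})=b_x^{\rm out}(u)-b_x^{\rm in}(u).$$
The second component of $u$ yields $Y_{x,-}$ in the same way. Replacing $f$ by $-f'$ yields $\delta(Y_{x,\pm})$.

Fix such an $f$ with $\int f=1$. For $B\in\mathcal Y$ and $0<\eta\le1$, let $B_\eta=\int\mathrm dt\,f(t)\tau_{\eta t}(B)$. By (N3),
$$\mathfrak d(B_\eta)\le C_\eta\,\varepsilon/|\lambda| .$$

*Removing the time average.* We have
$$B_\eta-B=\int\mathrm dt\,f(t)\int_0^{\eta t}\mathrm ds\,\tau_s(\delta B).$$
So (5.2) and (5.3) give $\mathfrak d(B_\eta-B)\le C\eta(\mathfrak d_*+\varepsilon)$. With (5.4), we obtain
$$\mathfrak d_*\le C\eta\,\mathfrak d_*+C'_\eta\,\varepsilon/|\lambda| .$$
Choosing $\eta$ such that $C\eta\le1/2$ completes the proof. $\square$

## 6. Currents and gradients as sums of defects

In this section $E=0$ and $z=1$. Only imaginary times occur.

### 6.1 Atoms

For $0\le r\le1$, let $\mathcal P_{x,r}$ be the following map. It substitutes $rb_x(u)+\sqrt{1-r^2}\,b'(u)$ for $b_x(u)$, where $b'$ is an auxiliary reservoir, and then takes the expectation over $b'$ in the state (2.2). It is a contraction in the operator norm.

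The map $\mathcal P_{x,r}$ multiplies a Wick monomial of degree $m$ in $b_x$ by $r^m$, where Wick ordering refers to $\omega_{\rm R}$. In particular, $\mathcal P_{x,0}F$ does not involve the reservoir at $x$, and
$$[b_y(u),\mathcal P_{x,r}F\}=r^{\delta_{xy}}\,\mathcal P_{x,r}[b_y(u),F\}.\tag{6.1}$$

An *atom* is a product of three factors:

- a number of modulus at most $1$;
- a monomial $\prod_xm_x$, with $m_x\in\{1,n_x,1-n_x,c_x,c_x^*\}$, that contains equally many $c$'s and $c^*$'s;
- an operator built from $1$ and from fields $b_x(u)$, $|u|\le1$, by taking products and applying maps $\mathcal P_{x,r}$.

Atoms have norm at most $1$. Products of atoms are atoms, and so are the words in (D). An atom has *size* $\ell\ge1$ if its construction uses at most $\ell$ fields $b$ and only sites in $\Lambda_\ell$.

Let $F$ be an atom of size $\ell$. By the Leibniz rule and (6.1), there are at most $\ell$ sites $x_i$, functions $u^i$ with $|u^i|\le1$, and atoms $F^i$ of size $\ell$, such that
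$$[b_x(u),F\}=\sum_{i:\,x_i=x}(u,u^i)F^i\qquad\text{for all }x,u.\tag{6.2}$$
With (4.1) and Lemma 4.1 *i*, this gives
$$\|F\|_*\le C\ell^d.\tag{6.3}$$

An *elementary pair* $(B,K)$ of size $\ell$ consists of an operator $B\in\{n_x,\ c_x^*c_y,\ b_x(u)\}$, with $x\neq y$ in $\Lambda_\ell$ and $|u|_\beta\le1$, and of an atom $K$ of size $\ell$ and of the same parity.

### 6.2 The reduction

Write $h_j=c^*_{e_j}c_0$. Since $[h_j^*,h_j]=n_0-n_{e_j}$, we have
$$n_0-n_{e_j}=\Delta^0(h_j,h_j^*)-R_j,\qquad R_j:=h_j^*\big(\tau^0_{\mathrm i\beta}(h_j)-h_j\big).\tag{6.4}$$

**Proposition 6.1.** *For every $Q\ge1$ there are $\beta_Q,C_Q>0$ such that the following holds for $\beta\le\beta_Q$. Let $\mathcal N$ be a continuous seminorm on $\mathfrak A^0$ such that*
$$\mathcal N(\Delta^0(B,K))\le\eta\,Q^\ell\tag{6.5}$$
*for all $\ell$ and all elementary pairs of size $\ell$. Then*
$$\mathcal N(J_{0,j})\le C_Q\,\eta,\qquad\mathcal N(R_j)\le C_Q\,\beta\eta .$$

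In all applications, $Q$ is a constant in the sense of Section 3.1, determined without using this proposition. We then take $\beta_0\le\beta_Q$ and write $C$ for $C_Q$.

*Proof.* Modulo defects, we will simplify an atom one site at a time. Because charge is conserved, factors $n_x$ cannot be removed. We collect them at standard positions.

Enumerate $\Lambda$ as $y_1,y_2,\dots$, with $|y_i|$ non-decreasing. For $0\le M\le|\Lambda|$, put $A_M=\{y_1,\dots,y_M\}$ and $n_{A_M}=\prod_{x\in A_M}n_x$. We say that an even atom of size $\ell$ has the *label* $(M,X,\ell)$ if:

- $X\cup A_M\subset\Lambda_\ell$;
- its reservoir factor is supported in $X$;
- for $x\notin X$, we have $m_x=n_x$ if $x\in A_M$, and $m_x=1$ otherwise.

The *weight* of this label is $w=(16Q)^{|X|}(2Q)^\ell$.

**Claim.** *Let $\phi$ be a bounded linear functional such that $|\phi|$ satisfies (6.5) and $\phi(n_{A_M})=0$ for all $M$. Then $|\phi(F)|\le C_Q\eta w$ for every labelled atom $F$.*

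Let $\Theta$ be the supremum of $|\phi(F)|/w$ over all labelled atoms. Then $\Theta\le\|\phi\|<\infty$. Fix $F$ with label $(M,X,\ell)$ and weight $w$. If $X=\emptyset$, then $F$ is a multiple of $n_{A_M}$ and $\phi(F)=0$. So let $X\ne\emptyset$.

If $y_M\in X$, then $(M-1,X,\ell)$ is also a label of $F$. We may therefore assume that $M=0$ or $y_M\notin X$. We choose $x=y_{M+1}$ if this site belongs to $X$, and any $x\in X$ otherwise.

Write $F'\approx F''$ if $|\phi(F'-F'')|\le C_Q(\eta+\beta\Theta)w$. The Dyson words below are attached to $x$ and to at most one further site in $\Lambda_{\ell+1}$. Multiplication by such a word of order $m$ increases $|X|$ by at most $m+1$ and $\ell$ by at most $C(m+1)$. It thus multiplies the weight by at most $C_Q^{m+1}$. By (D), for small $\beta$, a full Dyson series costs a factor $C_Q$, and its terms of order $m\ge1$ cost a factor $C_Q\beta$.

*(a) Removing the reservoir at $x$.* Identify Wick polynomials with an exterior algebra. Then $[b_x(u),\cdot\,\}$ is contraction with $u$. By (2.2), exterior multiplication by $u$ is the map
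$$G\mapsto b_x(u)G-[b_x(\varrho_\beta u),G\}.$$
For odd $G$, this equals $b_x(v)G-G\,\alpha_{\mathrm i\beta}(b_x(v))$, where $v=(1-\varrho_\beta)u$, because $\mathrm e^{-\beta q}(1-\varrho_\beta)=\varrho_\beta$. The multipliers $\mathrm e^{-sq}(1-\varrho_\beta)$, $0\le s\le\beta$, and their derivatives are uniformly bounded, so $|v|_\beta\le C|u|$.

We compute $\partial_r\mathcal P_{x,r}F$ from Euler's identity for the degree, using (6.1) and (6.2). With $v^i=(1-\varrho_\beta)u^i$, the result is
$$F-\mathcal P_{x,0}F=\int_0^1\mathrm dr\sum_{i:\,x_i=x}\Big(-\Delta^0\big(b_x(v^i),\mathcal P_{x,r}F^i\big)+(\mathcal P_{x,r}F^i)\,(\tau^0_{\mathrm i\beta}-\alpha_{\mathrm i\beta})(b_x(v^i))\Big).\tag{6.6}$$
The defects contribute at most $C\ell\eta Q^\ell\le C\eta w$ to $\phi$.

In the remaining terms, we must avoid the factor $\ell$ coming from the sum over $i$. Duhamel's formula gives
$$(\tau^0_{\mathrm i\beta}-\alpha_{\mathrm i\beta})(b_x(v))=\mathrm i\int_0^\beta\mathrm ds\,\tau^0_{\mathrm is}\big(Y_x(\mathrm e^{-(\beta-s)q}v)\big).$$
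Moreover,
$$(g_\pm,\mathrm e^{-(\beta-s)q}v^i)=(g^s_\pm,u^i),\qquad g^s_\pm:=\mathrm e^{-sq}(1-\varrho_\beta)g_\pm .$$
Hence (6.2) allows us to carry out the sum over $i$. The remaining terms of (6.6) add up to
$$-\lambda\int_0^1\mathrm dr\int_0^\beta\mathrm ds\sum_\pm\pm\,\mathcal P_{x,r}\big(b_x(g^s_\mp)F-Fb_x(g_\mp^s)\big)\,\tau^0_{\mathrm is}(Y_{x,\pm}).$$
After expanding the last factor, this contributes at most $C_Q\beta\Theta w$ to $\phi$. Thus $F\approx\mathcal P_{x,0}F$, and we may assume that the reservoir factor of $F$ is supported in $X\setminus\{x\}$.

*(b) The case $m_x\in\{c_x,c_x^*\}$.* We use
$$[B,K]=-\Delta^0(B,K)+K\big(\tau^0_{\mathrm i\beta}(B)-B\big).\tag{6.7}$$
Since $F=\pm[n_x,F]$, it follows that $F\approx0$.

*(c) The case $m_x\in\{1,n_x,1-n_x\}$.* Here $F$ is a sum of at most two atoms $F'$ with $m_x\in\{1,n_x\}$. We show that each satisfies $F'\approx F''$, where $F''$ has a label $(M',X\setminus\{x\},\ell+1)$.

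If $m_x$ is the factor prescribed by $A_M$, take $F''=F'$ and $M'=M$. If $x=y_{M+1}$ and $m_x=n_x$, take $F''=F'$ and $M'=M+1$. Two cases remain:

- $x\in A_M$ and $m_x=1$. Put $y=y_M$ and $M'=M-1$.
- $x\notin A_{M+1}$ and $m_x=n_x$. Put $y=y_{M+1}$ and $M'=M+1$.

In both cases $y\notin X$, by our choices of $M$ and $x$. Let $F''$ be obtained from $F'$ by exchanging the factors at $x$ and $y$. It has the required label. Furthermore, for an atom $G$ with $m_x=m_y=1$,
$$F'-F''=\pm(n_x-n_y)G=\pm[c_x^*c_y,\,c_y^*c_xG].$$
By (6.7), $F'\approx F''$.

Each $F''$ has weight $w/8$. Therefore
$$\Theta\le\tfrac14\Theta+C_Q(\eta+\beta\Theta),$$
and the claim follows for small $\beta$.

*Conclusion.* The Gibbs states $\omega_{\beta,N'}$, $0\le N'\le|\Lambda|$, span a space $\mathcal G$ of dimension $|\Lambda|+1$, and they annihilate all defects. Suppose that $\psi\in\mathcal G$ vanishes on every $n_{A_M}$. By the claim with $\eta=0$, it vanishes on all polynomials in the $n_x$. In particular it vanishes on the projections onto fixed particle number, so $\psi=0$. Hence $\psi\mapsto(\psi(n_{A_M}))_M$ is a bijection from $\mathcal G$ to $\mathbb C^{|\Lambda|+1}$.

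Let $F$ be $J_{0,j}$ or $R_j$. Every element of $\mathcal G$ vanishes on $F$, by translation and inversion symmetry and (6.4). By the Hahn–Banach theorem, there is a linear functional $\phi$ with $|\phi|\le\mathcal N$ and $\phi(F)=\mathcal N(F)$. Subtracting an element of $\mathcal G$, we arrange that $\phi(n_{A_M})=0$ for all $M$. This changes neither $\phi(F)$ nor the values of $\phi$ on defects.

Now apply the claim, using labels with $M=0$. The current consists of two atoms of weight at most $C_Q$. By (D), $R_j$ is a superposition of atoms of total weight at most $C_Q\beta$. $\square$

**Corollary 6.2.** *If $\mathcal N$ is an $\varepsilon$-admissible seminorm on $\mathfrak A^0$, then*
$$\mathcal N(J_{0,j})+\mathcal N(n_0-n_{e_j})\le C\varepsilon/|\lambda| .$$

*Proof.* For distinct $x,x',y$ we have $c_x^*c_y=[c_x^*c_{x'},c_{x'}^*c_y]$. Hence, for $x\ne y$ in $\Lambda_\ell$, the operator $c_x^*c_y$ is an iterated commutator of at most $2\ell$ letters along a self-avoiding path in $\Lambda_\ell$. By Proposition 5.1 and (6.3), condition (6.5) holds with $\eta=\varepsilon/|\lambda|$ and a constant $Q$. Apply Proposition 6.1 and (6.4). $\square$

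### 6.3 Density correlations

For the lower bounds, we must exclude that the gas separates into empty and completely filled regions. Let $\bar\omega$ be an $N$-particle state on $\mathfrak A^0$ whose restriction to functions of the $n_x$ is translation-invariant. Set
$$G(y)=\bar\omega(n_0(1-n_y))=\tfrac12\bar\omega((n_0-n_y)^2),\qquad G_*=\max_jG(e_j).$$

Let $F$ be a product of contractions in $\mathfrak A^0$, each supported in $\Lambda_\ell$ or equal to some $n_y$. If one of the factors is a hop $c_x^*c_{x'}$, $x\neq x'$, then
$$|\bar\omega(F)|\le C\ell^dG_* .\tag{6.8}$$
To see this, let $\Pi$ project onto the configurations in which $\Lambda_\ell$ is neither empty nor full. It commutes with all factors, and the hop vanishes on the range of $1-\Pi$. So $F=\Pi F\Pi$ and $|\bar\omega(F)|\le\bar\omega(\Pi)$. Finally, $\Pi\le\sum(n_x-n_{x'})^2$, where the sum is over the bonds of $\Lambda_\ell$.

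**Lemma 6.3.** *Suppose that $|\bar\omega(\Delta^0(B,n_yK))|\le\eta Q^\ell$ for all $y$ and all elementary pairs of size $\ell$, with a constant $Q$. Then*
$$|G(y)-G(y-e_j)|\le C\big(\eta+\beta G_*\mathrm e^{-|y|}\big)\qquad\text{for }y\notin\{0,e_j\}.\tag{6.9}$$
*Moreover, for every $j$,*
$$G_*\le2G(e_j)+C\eta,\qquad\chi\le C(G_*+L\eta).\tag{6.10}$$

*Proof.* We have
$$n_y\Delta^0(B,K)=\Delta^0(B,n_yK)+[B,n_y]K .$$
The last term vanishes unless $B$ is a hop with an endpoint at $y$. In that case $|y|\le\ell$, and the term equals $\pm BK$. By (6.8), the seminorm $|\bar\omega(n_y\,\cdot\,)|$ therefore satisfies (6.5), with $\eta+G_*\mathrm e^{-|y|}$ in place of $\eta$ and a larger constant $Q$.

Multiply (6.4) by $n_y$, which commutes with $h_j$ if $y\notin\{0,e_j\}$. The left side has expectation $G(y-e_j)-G(y)$. The defect contributes at most $Q\eta$, and Proposition 6.1 bounds the contribution of $R_j$. This gives (6.9).

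For $i\ne j$, compare $G(e_i)$ and $G(e_j)$ with $G(e_i+e_j)$. This yields the first inequality of (6.10), for small $\beta_0$.

Next, sum (6.9) along a shortest path from $y$ to a neighbour of $0$. This gives $G(y)\le C(G_*+L\eta)$. The average of $G$ over $\Lambda$ equals $\chi$, because the number of particles is $N$. $\square$

## 7. Entropy production

We use the following standard facts. Let $\mu$ be a $\beta$-KMS state of a $C^*$-dynamics $\alpha'$ with generator $\delta'$, and let $\mathcal S(\omega|\mu)\ge0$ be Araki's relative entropy.

- **(E1)** [19, Proposition 5.3.7] The function $t\mapsto\mu(A\alpha'_t(B))$ extends to a function $\mathcal F_{A,B}$ that is continuous on $0\le\operatorname{Im}t\le\beta$ and analytic inside. It satisfies $|\mathcal F_{A,B}|\le\|A\|\|B\|$ and $\mathcal F_{A,B}(\mathrm i\beta)=\mu(BA)$.
- **(E2)** [20, Chapter 12] For $P=P^*$, let $\log Z(P)=\max_\omega(\omega(P)-\mathcal S(\omega|\mu))$. The maximizer $\mu^P$ is a $\beta$-KMS state for the generator $\delta'-\mathrm i\beta^{-1}[P,\cdot\,]$. It depends continuously on $P$, and it is the derivative of $\log Z$ at $P$.
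- **(E3)** [21] If $U$ is a unitary in the domain of $\delta'$, then $\mathcal S(\omega(U^*\cdot U)|\mu)=\mathcal S(\omega|\mu)-\mathrm i\beta\,\omega(U^*\delta'(U))$.

In this section, time-evolved operators are evaluated at $z=1$, which does not increase norms. Let $\mu$ be the product of $\omega_{\rm R}$ and the normalized trace on the particle Fock space. It is a KMS state for $\delta_{\rm R}=\mathrm i[H_{\rm R},\cdot\,]$, and $\mathcal S(\omega_0|\mu)\le|\Lambda|\log2$. Put $\mu_T=\mu(U_T\cdot U_T^*)$.

The equation for $U_t$ gives
$$\partial_t\big(U_t^*\delta_{\rm R}(U_t)\big)=-\mathrm i\tau_t(\delta_{\rm R}W),\qquad\text{while}\qquad\delta(W)=\delta_{\rm R}(W)+E\sum_xJ_{x,1}.$$
By (E3), we obtain the entropy balance
$$0\le\mathcal S(\omega_0|\mu_T)=\mathcal S(\omega_0|\mu)+\beta\big(E|\Lambda|TJ_T+\omega_0(W)-\omega_T(W)\big).$$
Since $\|W\|\le C|\Lambda|$, there is a constant $C_0$ such that
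$$\Sigma_T:=\beta EJ_T+\frac{C_0}T\ \ge\ \frac1T+\frac{\mathcal S(\omega_0|\mu_T)}{T|\Lambda|}.\tag{7.1}$$

**Proposition 7.1.** *For $T\ge1$, the seminorm*
$$\mathcal N_T(F)=\Big(\frac1{T|\Lambda|}\sum_x\int_0^T\mathrm dt\,|\omega_t(F_x)|^2\Big)^{1/2}$$
*is $C\Sigma_T^{1/2}$-admissible.*

*Proof.* Property (N1) is clear. Property (N2) follows from $\mathcal N_T(\tau_tF)^2\le\mathcal N_T(F)^2+|t|\|F\|^2/T$. In (N3) we may take $x=0$ and $|u|_\beta=\|K\|_*=1$.

*Incoming fields.* The density of $\omega_0$ with respect to $\mu$ commutes with the reservoir fields. So the KMS property of $\mu$ gives
$$\omega_0\big(A\,b_x(\mathrm e^{-\beta q}u_t)-b_x(u_t)A\big)=0\qquad\text{for all }A .$$
By (4.5), $|\omega_t(\Delta(b_x^{\rm in}(u),K_x))|\le C\langle t\rangle^{-3}$. The seminorm of this defect is thus at most $CT^{-1/2}$.

*Outgoing fields.* The fields $b_x^T(u)=U_T^*b_x(u)U_T$ evolve freely under the dynamics for which $\mu_T$ is a KMS state. We denote the generator of that dynamics by $\delta'$. Define
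$$\Psi_x(t)=\tau_t(K_x)\,b_x^T(\mathrm e^{-\beta q}u_t)-b^T_x(u_t)\,\tau_t(K_x).$$
We have $b_x^T(u_t)=\tau_t(b_x^{T-t}(u))$. By (4.5), $\Psi_x(t)$ differs from $\tau_t\Delta(b_x^{\rm out}(u),K_x)$ by at most $C\langle T-t\rangle^{-3}$ in norm. It therefore suffices to prove
$$\sum_x\int_0^T\mathrm dt\,|\omega_0(\Psi_x(t))|^2\le C\,\mathcal S(\omega_0|\mu_T).\tag{7.2}$$

For continuous complex functions $\xi_x(t)$, put
$$P_t=\sum_y\int_t^T\mathrm dt'\,\big(\xi_y(t')\Psi_y(t')+\text{h.c.}\big).$$
Let $\mu^{(t)}$ be the perturbation of $\mu_T$ by $P_t$, as in (E2). Since $P_T=0$,
$$\log Z(P_0)=2\operatorname{Re}\sum_x\int_0^T\mathrm dt\,\xi_x(t)\,\mu^{(t)}(\Psi_x(t)).\tag{7.3}$$

Fix $x$ and $t$. Put $A=\tau_t(K_x)$ and $B_s=b_x^T(\mathrm e^{-(\beta-s)q}u_t)$, so that $\partial_sB_s=-\mathrm i\delta'(B_s)$ for $0<s<\beta$. Let $\mathcal F$ be the function of (E1) for the state $\mu^{(t)}$ and its dynamics. Then
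$$\frac{\mathrm d}{\mathrm ds}\mathcal F_{A,B_s}(\mathrm is)=\beta^{-1}\mathcal F_{A,[P_t,B_s]}(\mathrm is).$$
The values of $\mathcal F_{A,B_s}(\mathrm is)$ at $s=0$ and $s=\beta$ differ by $\mu^{(t)}(\Psi_x(t))$. Hence
$$|\mu^{(t)}(\Psi_x(t))|\le\sup_{0\le s\le\beta}\|[P_t,B_s]\| .\tag{7.4}$$

The operator $P_t$ involves only times $t'\ge t$, so causality applies. Indeed,
$$B_s=\tau_{t'}\big(b_x^{T-t'}(v_{t-t'})\big),\qquad v=\mathrm e^{-(\beta-s)q}u,\quad|v|\le1 .$$
The brackets of $B_s$ with $\tau_{t'}(K_y)$ are bounded by (4.8). Its brackets with the fields in $\Psi_y(t')$ are bounded by (2.1) and (4.1). Using translation invariance, we find, for $0\le t\le t'\le T$,
$$\sup_s\|[\Psi_y(t'),B_s]\|\le\Gamma(x-y;t,t'),\qquad\sum_x\Gamma(x;t,t')\le C\langle t'-t\rangle^{-3}.$$
By (7.3), (7.4) and Schur's test,
$$\log Z(P_0)\le C_1\sum_x\int_0^T\mathrm dt\,|\xi_x(t)|^2 .$$
Finally, (E2) gives $\omega_0(P_0)\le\mathcal S(\omega_0|\mu_T)+\log Z(P_0)$. The choice $\xi_x(t)=C_1^{-1}\overline{\omega_0(\Psi_x(t))}$ yields (7.2). $\square$

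## 8. The equilibrium regime $E=0$

In this section we drop the superscript $0$.

*Proof of Theorem 3.2.* Here $\Sigma_T=C_0/T$. Proposition 7.1 and Corollary 6.2 give
$$T\mathcal N_T(J_{0,j})^2+T\mathcal N_T(n_0-n_{e_j})^2\le C\lambda^{-2}.$$
Letting $T\to\infty$ proves (3.2). Inequality (3.3) follows from (2.3), summation by parts and the Cauchy–Schwarz inequality. Inequality (3.4) follows from the Poincaré inequality on $\Lambda$. $\square$

For Theorem 3.1 we need an $\mathrm L^2$-version of Proposition 7.1.

**Lemma 8.1.** *Let $\Psi=\Delta(B,K)$, where $B=b_0^{\rm in/out}(u)$ and $|u|_\beta,\|K\|_*\le1$. For all $k$ and all $f\in \mathrm L^1\cap\mathrm L^2$,*
$$\Big\|\int\mathrm dt\,f(t)\tau_t(\hat\Psi(k))\Big\|_\beta\le C\|f\|_{\mathrm L^2}.\tag{8.1}$$
*Moreover, for $t\ge0$ in the outgoing case and $t\le0$ in the incoming case,*
$$\big|\omega_\beta\big(\tau_t(\hat n(k))^*\,\hat\Psi(k)\big)\big|\le C|k|\langle t\rangle^{-3}.\tag{8.2}$$

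*Proof.* We treat the outgoing case. The incoming case is the same, with the sign of $t$ reversed. For $A\in\mathfrak A$, the KMS condition gives $\omega_\beta(A\Psi)=\omega_\beta([B,A]K)$. Hence
$$|\omega_\beta(\tau_t(A)\Psi)|\le\|[b_0^{\rm out}(u_{-t}),A]\| .\tag{8.3}$$

First take $A=\Psi_x^*$. By (4.8), (2.1) and (4.1),
$$\sum_x|\omega_\beta(\tau_t(\Psi_x)^*\Psi)|\le C\langle t\rangle^{-3}\qquad(t\ge0).$$
The left side is even in $t$, by stationarity and translation invariance. Young's inequality now gives (8.1).

Next take $A=\sum_x\mathrm e^{\mathrm ik\cdot x}n_x$, so that the left sides of (8.2) and (8.3) coincide. This operator commutes with the fields $b_0(u)$. Since $\tau_s(Y_{0,\pm})$ commutes with $\sum_xn_x$, (4.7) gives
$$\|[\tau_s(Y_{0,\pm}),A]\|\le\sum_x|\mathrm e^{\mathrm ik\cdot x}-1|\,\|[\tau_s(Y_{0,\pm}),n_x]\|\le C|k|\langle s\rangle^{d+1}.$$
Inserting (4.4) into (8.3) and using (4.1) proves (8.2). $\square$

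**Lemma 8.2.** *For $k\ne0$, $\|\hat n(k)\|_\beta^2\ge c\chi$.*

*Proof.* Lemma 6.3 applies to $\bar\omega=\omega_\beta$, with $\eta=0$. We have $\|\hat n(k)\|_\beta^2=-\sum_y\mathrm e^{-\mathrm ik\cdot y}G(y)$, and therefore
$$p_j\|\hat n(k)\|_\beta^2=\sum_y(1-\mathrm e^{-\mathrm ik\cdot y})\big(G(y)-G(y-e_j)\big).$$
The term $y=0$ vanishes, and the term $y=e_j$ equals $p_jG(e_j)$. By (6.9), the remaining terms add up to at most $C\beta|k|G_*$ in modulus. Choose $j$ with $|p_j|\ge c|k|$, and apply (6.10). $\square$

*Proof of Theorem 3.1.* *i.* By (8.1), the seminorm
$$F\mapsto\Big\|\int\mathrm dt\,f(t)\tau_t(\hat F(k))\Big\|_\beta$$
is $C\|f\|_{\mathrm L^2}$-admissible. Corollary 6.2 bounds it by $C|\lambda|^{-1}\|f\|_{\mathrm L^2}$ for $F=J_{0,j}$ and for $F=n_0-n_{e_j}$. Since $f$ is arbitrary, the spectral measures of $\hat J_j(k)$ and of $\bar p_j\hat n(k)$ have densities bounded by $C\lambda^{-2}$.

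In particular, $|k|^2S(k,\nu)\le C\lambda^{-2}$. By (2.3), we also have $\nu^2S(k,\nu)\le C\lambda^{-2}|k|^2$. Together, these inequalities prove *i*.

*ii.* Fix $k\neq0$, and write $\hat n=\hat n(k)$ and $D(t)=\|\tau_t(\hat n)-\hat n\|_\beta$. Taking $f=1_{[0,t]}$ above gives
$$D(t)^2\le C\lambda^{-2}|k|^2t,\tag{8.4}$$
which is the upper bound on $\sigma$.

For the lower bound, let $T\ge1$ and define
$$\mathcal N(F)=\sup_{t_0\in\mathbb R}\ \langle t_0/T\rangle^{-1}\Big|\int_{t_0}^{t_0+T}\mathrm dt\;\omega_\beta\big(\hat n^*\,\tau_t(\hat F(k))\big)\Big| .$$
Properties (N1) and (N2) are clear. To check (N3) for an outgoing defect $\Psi$, choose an integer $m$ with $mT\ge t_0+T$ and $|m|\le2\langle t_0/T\rangle$. We replace $\hat n$ by $\tau_{mT}(\hat n)$.

Since $\|\tau_{mT}(\hat n)-\hat n\|_\beta\le|m|D(T)$, (8.1) shows that this changes the integral by at most $C|m|D(T)\sqrt T$. By (8.2), the new integral is at most $C|k|$. For an incoming defect, we choose $mT\le t_0$ instead. Thus $\mathcal N$ is $C(D(T)\sqrt T+|k|)$-admissible.

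Apply Corollary 6.2 to $n_0-n_{e_j}$, where $|p_j|\ge c|k|$, and take $t_0=0$:
$$|k|\,\Big|\int_0^T\mathrm dt\,\omega_\beta(\hat n^*\tau_t(\hat n))\Big|\le\frac C{|\lambda|}\big(D(T)\sqrt T+|k|\big).\tag{8.5}$$
The real part of the integrand is $\|\hat n\|_\beta^2-D(t)^2/2$. By Lemma 8.2 and (8.4), it is at least $c\chi$ if $T\le c\lambda^2\chi/|k|^2$. If, in addition, $T\ge C/(|\lambda|\chi)$, the last term of (8.5) can be absorbed. We obtain $D(T)^2\ge c\lambda^2\chi^2|k|^2T$, and (3.1) completes the proof. $\square$

## 9. Proof of Theorem 3.3

Proposition 7.1 controls the defects of the driven dynamics, whereas Section 6 concerns those of $\tau^0$. We compare them in a local gauge.

Let $\gamma:\mathfrak A^0\to\mathfrak A$ be the $*$-homomorphism that replaces $c_x^*$ by $z^{x^1}c_x^*$ and fixes the reservoir fields. It maps $c^*_{x+e_j}c_x$ to $h_{x,j}$, except on the bonds where the coordinate $x^1$ jumps. Define a state on $\mathfrak A^0$ by
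$$\bar\omega(F)=\frac1{T|\Lambda|}\sum_x\int_0^T\mathrm dt\;\omega_t\big((\gamma F)_x\big).$$
It is of the type considered in Section 6.3, and $\bar\omega(J_{0,1})=J_T$. We use the notation $G$, $G_*$ of that section, and we set
$$\varepsilon=|\lambda|^{-1}\Sigma_T^{1/2}+\mathrm e^{-L}.$$

**Lemma 9.1.** *There is a constant $Q$ such that, for every elementary pair $(B,K)$ of size $\ell$ and for $K'=K$ or $K'=n_yK$,*
$$|\bar\omega(\Delta^0(B,K'))|\le Q^\ell(\varepsilon+\beta EG_*).\tag{9.1}$$
*Furthermore,*
$$\big|\bar\omega(\Delta^0(h_1,h_1^*))+(\mathrm e^{\beta E}-1)G(e_1)\big|\le C(\varepsilon+\beta^2EG_*).\tag{9.2}$$

*Proof.* If $\ell\ge L/2-1$, the left side of (9.1) is at most $C\le C\mathrm e^{2\ell+2-L}$. So let $\ell<L/2-1$, and write
$$\gamma\Delta^0(B,K')=\Delta(\gamma B,\gamma K')-\gamma(K')\big(\tau_{\mathrm i\beta}(\gamma B)-\gamma\tau^0_{\mathrm i\beta}(B)\big).\tag{9.3}$$
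As in Corollary 6.2, $\gamma B$ is a letter or an iterated commutator of at most $2\ell$ letters. The proof of (6.3) gives $\|\gamma K'\|_*\le C\ell^d$. By Propositions 7.1 and 5.1, the space-time average of the first term on the right side of (9.3) is at most $C^\ell\varepsilon$.

In the second term we expand both evolutions, using the same sequences of terms of $W$. Consider the words of order $m$.

Suppose first that $\ell+r_0m<L/2-1$. Then each term of the driven series equals $\gamma$ of the corresponding undriven term, multiplied by a number $\mathrm e^\vartheta$. This number comes from the action of $\alpha_{\mathrm is}$ on powers of $z$. Thus $|\vartheta|\le\beta E(2\ell+m)$, and $\vartheta=0$ unless the word contains a hop. By (D) and (6.8), order $m$ contributes at most
$$(C\beta)^m\,\beta E(2\ell+m)\mathrm e^{2\ell+m}\cdot C(\ell+r_0m)^dG_* .\tag{9.4}$$

If $\ell+r_0m\ge L/2-1$, we bound the two series separately in norm. Order $m$ then contributes at most
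$$2(C\beta)^m\mathrm e^{2\ell}\le2(C\beta)^m\mathrm e^{4\ell+2r_0m+2}\,\mathrm e^{-L}.$$
Summing over $m$ proves (9.1).

For $B=h_1$ and $K'=h_1^*$, the term $m=0$ is explicit. We have $\gamma h_1=zh_1$, $\alpha_{\mathrm i\beta}(z)=\mathrm e^{\beta E}z$ and $h_1^*h_1=n_0(1-n_{e_1})$. So this term contributes $-(\mathrm e^{\beta E}-1)G(e_1)$. The sum of (9.4) over $m\ge1$ is at most $C\beta^2EG_*$. This proves (9.2). $\square$

*Proof of Theorem 3.3.* By (9.1), Proposition 6.1 applies to the seminorm $|\bar\omega(\,\cdot\,)|$, with $\eta=\varepsilon+\beta EG_*$. Since $G_*\le1$, it gives
$$|J_T|\le C\Big(|\lambda|^{-1}\big(\beta E|J_T|+C_0/T\big)^{1/2}+\beta E+\mathrm e^{-L}\Big).$$
This implies (3.5).

For the lower bound, take the expectation of (6.4) with $j=1$. The left side vanishes, by translation invariance. The defect is evaluated in (9.2), and Proposition 6.1 gives $|\bar\omega(R_1)|\le C\beta\eta$. Therefore
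$$\beta E\,G(e_1)\le C(\varepsilon+\beta^2EG_*).\tag{9.5}$$
By (9.1), Lemma 6.3 applies with the same $\eta$. For small $\beta_0$, the first inequality of (6.10) gives $G_*\le4G(e_1)+C\varepsilon$. Together with (9.5), and again for small $\beta_0$, this yields
$$\beta E\,G_*\le C\varepsilon .$$
In particular, $\eta\le C\varepsilon$. The second inequality of (6.10) now reads
$$\chi\le C\varepsilon\Big(\frac1{\beta E}+L\Big).$$
Recalling the definitions of $\varepsilon$ and $\Sigma_T$, we conclude that
$$\beta EJ_T+\frac{C_0}T=\Sigma_T\ge c\lambda^2\Big(\frac{\chi\,\beta E}{1+\beta EL}\Big)^2-C\mathrm e^{-2L}.$$
This is (3.6). The last statement of the theorem follows by setting $E=V/L$ and letting $T\to\infty$, since the terms exponentially small in $L$ are negligible for large $L$. $\square$

## References

[1] W. De Roeck, J. Fröhlich, K. Schnelli, Quantum diffusion with drift and the Einstein relation I, arXiv:1306.4366.

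[2] W. De Roeck, J. Fröhlich, K. Schnelli, Quantum diffusion with drift and the Einstein relation II, arXiv:1306.4367.

[3] W. De Roeck, J. Fröhlich, A. Pizzo, Quantum Brownian motion in a simple model system, *Commun. Math. Phys.* 293 (2010).

[4] W. De Roeck, J. Fröhlich, Diffusion of a massive quantum particle coupled to a quasi-free thermal medium, *Commun. Math. Phys.* 303 (2011).

[5] W. De Roeck, A. Kupiainen, Diffusion for a quantum particle coupled to phonons in $d\ge3$, *Commun. Math. Phys.* 323 (2013).

[6] Y. Kang, J. Schenker, Diffusion of wave packets in a Markov random potential, *J. Stat. Phys.* 134 (2009).

[7] X. Han, S. A. Hartnoll, Locality bound for dissipative quantum transport, *Phys. Rev. Lett.* 121 (2018).

[8] J.-B. Bru, W. de Siqueira Pedra, From the 2nd law of thermodynamics to AC-conductivity measures of interacting fermions in disordered media, arXiv:1703.02276.

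[9] J. Fröhlich, M. Merkli, D. Ueltschi, Dissipative transport: thermal contacts and tunnelling junctions, *Ann. Henri Poincaré* 4 (2003).

[10] T. Prosen, Lower bounds on high-temperature diffusion constants from quadratically extensive almost conserved operators, arXiv:1310.8629.

[11] W. De Roeck, F. Huveneers, Asymptotic quantum many-body localization from thermal disorder, arXiv:1308.6263.

[12] M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, *Commun. Math. Phys.* 118 (1988).

[13] C. Kipnis, C. Landim, *Scaling Limits of Interacting Particle Systems*, Springer, 1999.

[14] N. Shiraishi, K. Saito, H. Tasaki, Universal trade-off relation between power and efficiency for heat engines, *Phys. Rev. Lett.* 117 (2016).

[15] T. Bergamaschi, C.-F. Chen, U. Vazirani, A structural theory of quantum metastability: Markov properties and area laws, preprint, 2025.

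[16] T. J. Lyons, W. Zheng, A crossing estimate for the canonical process on a Dirichlet space and a tightness result, *Astérisque* 157–158 (1988).

[17] V. Jakšić, C.-A. Pillet, Ergodic properties of classical dissipative systems I, *Acta Math.* 181 (1998).

[18] J. Fröhlich, D. Ueltschi, Some properties of correlations of quantum lattice systems in thermal equilibrium, *J. Math. Phys.* 56 (2015).

[19] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, 2nd ed., Springer, 1997.

[20] M. Ohya, D. Petz, *Quantum Entropy and Its Use*, Springer, 1993.

[21] V. Jakšić, C.-A. Pillet, A note on the entropy production formula, *Contemp. Math.* 327 (2003).
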